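\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ord}{ord}

\title[Simply connected surfaces and the Brauer--Manin principle]{Simply connected surfaces violating the Brauer--Manin principle: semistable pencils over function fields, quintics over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

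\begin{document}

\begin{abstract}
Kebekus, Pereira and Smeets found simply connected fourfolds over $\bF_p(t)$, for large $p$, with no rational point and no Brauer--Manin obstruction. Their method needs a fibration with many non-reduced fibres.

Over every global function field, we construct such examples among elliptic surfaces whose fibres are all reduced and nodal. Over every number field, we find them among smooth surfaces of any degree $d\ge5$ in $\bP^3$, and among smooth hypersurfaces of any degree $d\ge 2n-1$ in $\bP^n$. The function field result is unconditional. The number field results use the Bombieri--Lang statement, whose proof has recently been announced.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Brauer--Manin principle}
Let $Z$ be a smooth, projective, geometrically integral variety over a global field $K$. We say that $Z$ \emph{violates the Brauer--Manin principle} if $Z(\bA_K)^{\Br}\neq\emptyset$ and $Z(K)=\emptyset$. Most constructions of such varieties control rational points through a large fundamental group. Kebekus, Pereira and Smeets \cite{KPS} gave the first unconditional example that is geometrically simply connected. It is a fourfold over $\bF_p(t)$, for $p$ sufficiently large, fibred over an orbifold curve of general type. One would like to remove the restriction on the field, to lower the dimension, and to know how simple the geometry of an example can be.

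\subsection{Main result}
For a number field $K$, we refer to the following statement as (BL).
\begin{quote}
\emph{If $Y$ is a geometrically integral, projective $K$-variety of general type and of positive dimension, then $Y(K)$ is not Zariski dense.}
\end{quote}

\begin{thm}\label{main}
Let $K$ be a global function field, or a number field satisfying \textup{(BL)}. Then there is a smooth, projective, geometrically simply connected surface $Z$ over $K$ with $Z(\bA_K)^{\Br}\ne\emptyset$ and $Z(K)=\emptyset$. It can be chosen as follows.
\begin{enumerate}
\item If $K$ is a function field, then $Z$ has a genus one fibration over $\bP^1_K$ whose geometric fibres are all reduced, with at worst nodes.
\item If $K$ is a number field, then $Z$ is a surface of any prescribed degree $d\geq 5$ in $\bP^3_K$, and $\Br(Z)=\Br(K)$.
\end{enumerate}
\end{thm}

\begin{rem}[Status of (BL)]\label{status}
A proof of the strong Bombieri--Lang conjecture has recently been announced. The statement is reproduced in \cite[Thm.~2.1]{RD}, where it is attributed to Theorem~C(i) of reference~[5] of that paper. It reads as follows. Let $Y$ be geometrically integral, projective and of general type over a finitely generated field of characteristic zero. Then the complement of a certain proper closed subset of $Y$ has only finitely many points over each finitely generated extension. By that theorem, every number field satisfies (BL), and Theorem~\ref{main} holds over \emph{every} global field. We have not examined the announced proof, so we keep (BL) visible in each statement that depends on it.
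\end{rem}

\begin{rem}[Optimality]
Simply connected curves are conics, so the dimension cannot be lowered. The bound $d\ge5$ is optimal if the conjectures of Colliot-Th\'el\`ene--Sansuc on rational surfaces and of Skorobogatov on K3 surfaces hold. In Item~(1), the orbifold base of the fibration is $\bP^1$ with empty boundary, so no orbifold Mordell theorem applies to it.
\end{rem}

\subsubsection{Earlier results}
Skorobogatov \cite{Sko} found the first violation of the Brauer--Manin principle. Examples that also escape the \'etale Brauer--Manin obstruction are due to Poonen \cite{Po10}, and in dimension two to Harpaz--Skorobogatov \cite{HS} and Colliot-Th\'el\`ene--P\'al--Skorobogatov \cite{CTPS}. All of these have infinite fundamental group.

Over number fields, simply connected examples were deduced from Lang's conjectures by Sarnak--Wang \cite{SW} (hypersurfaces of very large degree over $\bQ$) and by Poonen \cite{Po01} (complete intersections), and from the $abc$ conjecture by Smeets \cite{Sme}. These have dimension at least three. The mere existence of a simply connected example under (BL) is therefore known. What is new here is the case of surfaces and the range of degrees.

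Over function fields, the closest work besides \cite{KPS} is that of Valloni \cite{Val}. He shows that the rational points of a certain K3 surface in characteristic two are not dense in its Brauer--Manin set. That surface does have rational points.

\subsection{Elliptic surfaces without horizontal curves of small genus}
In the proof of Item~(1), the following result takes the place of the orbifold Mordell theorem of \cite{KPS}. Semistable pencils are defined in Section~\ref{pencils}.

\begin{thm}\label{horizontal}
Given a prime $p$ and an integer $g\geq0$, there is a semistable pencil $\pi:X\to\bP^1$ over $\bF_p$, with four singular geometric fibres, such that the following holds.
\begin{enumerate}
\item Each of the fibres over $0$ and $\infty$ has an $\bF_p$-point at which $\pi$ is smooth.
\item If $C$ is a smooth, projective, connected curve of genus $g$ over $\overline{\bF}_p$, then every morphism $C\to X_{\overline{\bF}_p}$ has image in a fibre of $\pi$.
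\end{enumerate}
\end{thm}

The generic fibre of $\pi$ is a torsor under a high Frobenius twist of a fixed elliptic curve. We study it by descent along Frobenius and Verschiebung, a technique developed by Voloch \cite{Vol} and Ulmer \cite{Ulm}. The surface of Item~(1) is a twisted dihedral cover of $X$.

\subsection{Hypersurfaces over number fields}
The introduction of \cite{KPS} points to the lack of hypersurfaces of general type in $\bP^n_\bQ$, $n\ge4$, that fail the Hasse principle. Item~(2) is the case $n=3$ of the following density statement.

\begin{thm}\label{hyp}
Let $K$ be a number field satisfying \textup{(BL)}, let $n\ge3$ and $d\ge 2n-1$. Let $S$ be a finite set of places. For $v\in S$, let $U_v$ be a non-empty $v$-adically open set of smooth hypersurfaces of degree $d$ in $\bP^n_{K_v}$ that have $K_v$-points. Then there is a smooth hypersurface $Z\subset\bP^n_K$ of degree $d$ that lies in every $U_v$ and satisfies
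\[
Z(\bA_K)\neq\emptyset,\qquad \Br(Z)=\Br(K),\qquad Z(K)=\emptyset.
\]
\end{thm}

Applying Lang's conjecture to the total space of a family is an idea familiar from Caporaso--Harris--Mazur \cite{CHM}. We use a family over a product of two simple abelian varieties. The first factor is large, so that the family contains the very general hypersurface. The second is small, so that one can move along it without meeting a reducible hypersurface. This is what keeps local solubility under control.

For even degrees, a real place allows us to go almost down to the boundary $d=n+2$ of the general type range.

\begin{thm}\label{real}
Let $K$ be a number field that has a real place and satisfies \textup{(BL)}. Let $n\ge4$, and let $d\ge n+3$ be even. Then there are a finite set $S$ of places and a non-empty open set $U\subset\prod_{v\in S}K_v^{n+1}$ such that, for every $c\in K^{n+1}\cap U$, the hypersurface
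\[
x_0^d+\dots+x_n^d=(c_0x_0+\dots+c_nx_n)^d
\]
is smooth and violates the Brauer--Manin principle.
\end{thm}

\begin{rem}
We expect Theorem~\ref{hyp} to hold for all $d\ge n+2$. For surfaces, this is what it says. For $n\ge4$ and $n+2\le d\le 2n-2$, we prove nothing beyond Theorem~\ref{real}.
\end{rem}

\section{Notation and standard facts}

\subsection{Conventions}
``Simply connected'' always refers to the \'etale fundamental group over an algebraic closure. The Kodaira dimension $\kappa$ of a singular variety in characteristic zero is that of a resolution. The residue field at a finite place $v$ is $\bF_v$. Rational equivalence of zero-cycles is written $\sim$. On a proper variety, evaluation of Brauer classes on zero-cycles respects $\sim$, see \cite[\S6.4]{CTS}.

\subsection{Semistable pencils}\label{pencils}
A \emph{semistable pencil} is a morphism $\pi:Y\to\bP^1$ from a smooth, projective surface whose geometric fibres are smooth curves of genus one or of Kodaira type $I_r$, and which has at least one singular fibre.

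\begin{lem}\label{sc}
The total space of a semistable pencil is simply connected.
\end{lem}
\begin{proof}
Work over an algebraically closed field, and let $Y'\to Y$ be a connected \'etale cover of degree $e$. The fibres of $\pi':Y'\to\bP^1$ are reduced, so its Stein factorisation is \'etale over $\bP^1$, hence trivial. Thus $\pi'$ is again a semistable pencil. Write $\chi=\chi(\cO_Y)$. By Noether's formula, $12\chi$ is the number of nodes in the fibres. Hence $\chi>0$ and $\chi(\cO_{Y'})=e\chi$. The canonical bundle formula gives $\omega_Y=\pi^*\cO(\chi-2)$ and $\omega_{Y'}=\pi'^*\cO(e\chi-2)$. Since $\omega_{Y'}$ is the pull-back of $\omega_Y$, we get $e=1$.
\end{proof}

\subsection{Results from the literature}

\begin{fact}[Kato--Saito \cite{KS}]\label{ks}
On a smooth, projective, geometrically connected and simply connected variety over a finite field, every zero-cycle of degree zero is rationally equivalent to zero.
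\end{fact}

\begin{fact}\label{kod}
Let $T$ be a smooth, projective complex variety.
\begin{enumerate}
\item \textup{(Koll\'ar \cite{Kol})} If $T\to T'$ is a surjective morphism of normal, projective varieties with connected fibres, whose very general fibre is of general type or a point, then $\kappa(T)\ge\dim T-\dim T'+\kappa(T')$.
\item \textup{(Kawamata \cite{Kaw})} If $\kappa(T)=0$, then $T\to\Alb(T)$ is surjective with connected fibres.
\end{enumerate}
\end{fact}

\begin{fact}\label{evx}
If $n\geq3$ and $d\ge2n-1$, then every positive-dimensional subvariety of a very general hypersurface of degree $d$ in $\bP^n_\bC$ is of general type.
\end{fact}

Fact~\ref{evx} is due to Ein \cite{Ein} for subvarieties of dimension at least two. For curves it is due to Voisin \cite{Voi} if $n\ge4$, and to Xu \cite{Xu} if $n=3$.

\begin{fact}[Lang--Weil and Hensel]\label{lw}
Given $n$ and $d$, there is a constant $q_0$ with the following property. A hypersurface of degree $d$ in $\bP^n_{K_v}$ with geometrically integral reduction has a $K_v$-point as soon as $\#\bF_v\ge q_0$.
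\end{fact}

\part{Semistable pencils over function fields}

\section{Horizontal curves --- proof of Theorem~\ref{horizontal}}

Write $k=\overline{\bF}_p$, and fix an integer $m$ with $p^m>2g+4$.

\subsection*{Step 1. Frobenius twists of an elliptic curve}
Let $E$ be the following elliptic curve over $\bF_p(s)$:
\begin{align*}
y^2&=x(x-1)(x-s^2) &&\text{if } p\neq2,\\
y^2+(1+s)xy+sy&=x^3+sx^2 &&\text{if } p=2.
\end{align*}
It has multiplicative reduction at four geometric points, which we call cusps, and good reduction elsewhere. The cusps are $0$, $\infty$ and the roots of $s^2-1$ if $p\neq2$, or of $s^2+s+1$ if $p=2$. The Hodge bundle is $\cO(1)$. The Hasse invariant $H(s)$ is a section of $\cO(p-1)$ without zeros at the cusps. It is therefore a polynomial of degree exactly $p-1$.

Let $E_j=E^{(p^j)}$ be the curve obtained by substituting $s^{p^j}$ for $s$. It is semistable, with the same cusps, Hodge bundle $\cO(p^j)$ and Hasse invariant $H^{p^j}$.

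\begin{claim}\label{frob}
Let $C$ be a smooth, projective, connected $k$-curve of genus $g$, and let $f\in k(C)$ be non-constant. Then the coordinates of any point $Q=(x,y)$ of $f^*E_m$ over $k(C)$ are $p$th powers.
\end{claim}
\begin{proof}
The curve $f^*E_m$ is defined over $k(C)^p$. Pulling back invariant differentials along $Q$ therefore gives elements of $\Omega^1_{k(C)/k(C)^p}=\Omega^1_{k(C)/k}$. This defines a rational map of line bundles $\theta:f^*\cO(p^m)\dashrightarrow\Omega^1_C$.

Let $R$ be the completed local ring at a point of $C$. The pulled-back Weierstra\ss{} model is defined over $R^p$, and $Q$ extends to an $R$-point of it. If this point lies in the smooth locus, then $\theta$ is regular. Otherwise it passes through a node. There the completed local ring of the model is $R^p[[u,w]]/(uw-q)$ with $q\ne0$, and a generating invariant differential is a unit times $du/u$. In that case $\theta$ has at most a simple pole.

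At most $4\deg f$ points lie over the cusps. So $\theta$ is a regular section of a line bundle of degree at most $2g-2+(4-p^m)\deg f<0$, and $\theta=0$. Since $dx$ and $dy$ are multiples of the invariant differential, both vanish in $\Omega^1_{k(C)/k}$.
\end{proof}

\subsection*{Step 2. Construction of $X$}
Consider an elliptic curve $\mathcal E$ over an $\bF_p$-algebra $R$, with a generating invariant differential and Hasse invariant $h$. The kernel of the Verschiebung $V:\mathcal E^{(p)}\to\mathcal E$ is Cartier dual to the kernel of Frobenius, whose restricted Lie algebra is given by $\partial^p=h\partial$. This yields an exact sequence
\begin{equation}\label{am}
0\longrightarrow\ker V\longrightarrow\mathbb G_a\xrightarrow{\ z\mapsto z^p-hz\ }\mathbb G_a\longrightarrow0,
\end{equation}
compatible with base change; see \cite{AM}. Hence every torsor under $\ker V$ has the form $z^p-hz=b$, where $b\in R$ is unique modulo $\{w^p-hw : w\in R\}$.

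For $V:E_{m+1}\to E_m$, let $D$ be the torsor
\[
z^p-H(s)^{p^m}z=s.
\]
Let $X_\eta$ be the induced torsor under $E_{m+1}$ over $\bF_p(s)$, and let $\pi:X\to\bP^1$ be its minimal regular model.

The curve $X_\eta$ has a point over the fraction field of each strictly henselian local ring of $\bP^1$. Away from the cusps, this holds because its class extends to a torsor under a smooth group scheme. At the cusps it holds because the equation of $D$ is \'etale there. At $\infty$ one first rescales $z$ by $s^{p^m}$, which turns the right-hand side into $s^{1-p^{m+1}}$. Thus $X$ is \'etale locally on $\bP^1$ isomorphic to the minimal regular model of $E_{m+1}$. In particular, $\pi$ is a semistable pencil with four singular geometric fibres.

At $0$ and at $\infty$, the reduced equation of $D$ has the simple root $z=0$. So $X$ has a section over each of the two henselian local rings. As $X$ is regular, these sections lie in the smooth locus of $\pi$. This proves Item~(1).

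\subsection*{Step 3. Reduction to separable maps}
Assume that Item~(2) fails for a curve $C$. Then there is a non-constant $f\in k(C)$ such that $f^*X_\eta$ has a $k(C)$-point. Choose $f$ of minimal degree. By the cohomology sequence of $V$, there is a point $Q\in(f^*E_m)(k(C))$ with
\begin{equation}\label{iso}
f^*D\cong V^{-1}(Q).
\end{equation}

Suppose that $f=f_1^p$. Since $E_m$ and $D$ are defined over $\bF_p(s)$, their pull-backs by $f$ arise from their pull-backs by $f_1$ through the Frobenius of $k(C)$. By Claim~\ref{frob}, $Q$ arises in the same way from a point $Q_1$ of $f_1^*E_m$. The torsors $f_1^*D$ and $V^{-1}(Q_1)$ are \'etale over $k(C)$, and they become isomorphic over a purely inseparable extension. They are thus isomorphic, and $f_1^*X_\eta$ has a point. This contradicts minimality. Hence $df\ne0$.

\subsection*{Step 4. Ramification at the supersingular points}
By Claim~\ref{frob}, $Q$ is the Frobenius pull-back of a point $Q'$ of $f^*E_{m-1}$. Let $c\in C$ be a zero of $H(f)$, with local ring $R$. The curve $f^*E_{m-1}$ has good reduction at $c$, so $Q'$ extends over $R$. By \eqref{am}, the torsor $V^{-1}(Q')$ is given by some $b\in R$. Then $V^{-1}(Q)$ is given by $b^p$, and \eqref{iso} says that
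\[
f-b^p=w^p-H(f)^{p^m}w\qquad\text{for some } w\in k(C).
\]
The element $w$ is integral over $R$, so $w\in R$. Differentiating gives $df=-H(f)^{p^m}dw$, and hence $\ord_c df\ge p^m\ord_cH(f)$. Summing over all such $c$ and using the Riemann--Hurwitz formula, we obtain
\[
2g-2+2\deg f\ \ge\ p^m(p-1)\deg f.
\]
This contradicts $p^m>2g+4$ and proves Theorem~\ref{horizontal}. \qed

\section{Construction of the example --- proof of Theorem~\ref{main}(1)}

Let $K$ be a global function field of genus $g$ with field of constants $\bF_q$. Let $\pi:X\to\bP^1$ be given by Theorem~\ref{horizontal}, and write $k=\overline{\bF}_p$.

\subsection*{Step 1. A dihedral cover}
Fix an odd prime $\ell\ne p$. The \'etale $\bF_p$-group scheme $G=\mu_\ell\rtimes\bZ/2$ acts on $\bP^1$ by $u\mapsto\zeta u$ and $u\mapsto u^{-1}$. The dihedral group $G(k)$ has no fixed point. The quotient map is
\[
\psi(u)=u^\ell+u^{-\ell}-2.
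\]
Let $Y$ be the minimal resolution of the base change of $X$ along $\psi$. That base change has only singularities of type $A$, located over nodes of the fibres of $\pi$. Hence $Y\to\bP^1$ is a $G$-equivariant semistable pencil over $\bF_p$, with at most $8\ell$ singular geometric fibres. It is simply connected by Lemma~\ref{sc}.

The reduced preimages of the two points of Theorem~\ref{horizontal}(1) are $G$-stable subschemes $O_\ell\cong\mu_\ell$ and $O_2\cong\{0,\infty\}$ of $Y$. Write $O=O_\ell\sqcup O_2$. Every element of order two in $G(k)$ fixes exactly one point of $O(k)$.

\subsection*{Step 2. The twist}
Choose $\tau\in K$ of degree prime to $2\ell$, with a pole at every place $v$ for which $\#\bF_v<8\ell$. To find it, take a divisor of degree one and add a large multiple of $2\ell\sum v$, where $v$ runs over the support of that divisor and the places just named. By Riemann--Roch, the result is the polar divisor of a function. Let $P$ be the $G$-torsor over $K$ given by
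\[
u^\ell+u^{-\ell}=\tau^\ell .
\]
After the choice of a geometric point of $P$, the absolute Galois group of $Kk$ acts on $P$ through a homomorphism $\rho$ to $G(k)$.

\begin{claim}\label{torsor}
The homomorphism $\rho$ is surjective, and the image of each inertia group has order at most two. If $v$ is a pole of $\tau$, then $P/\mu_\ell$ has a $K_v$-point.
\end{claim}
\begin{proof}
Put $\alpha=u^\ell$. The function $\alpha+\alpha^{-1}$ has a zero of order one or two at a point different from $0$ and $\infty$. So $\alpha$ and $\alpha+\alpha^{-1}$ are independent modulo $\ell$th powers in $k(\alpha)$. By Kummer theory, $k(u,\tau)$ has degree $\ell^2$ over $k(\alpha)$, and therefore degree $2\ell$ over $k(\tau)$. Since $[Kk:k(\tau)]$ is prime to $2\ell$, the map $\rho$ is surjective.

The quotient $P/\mu_\ell$ is given by $\alpha^2-\tau^\ell\alpha+1=0$. At a pole $v$ of $\tau$, this polynomial splits over $K_v$, with roots of valuation $\pm\ell\, v(\tau)$. At every other place, its roots are units. Adjoining $\mu_\ell$ and $\alpha^{1/\ell}$ to $K(\alpha)$ thus gives an extension that is unramified everywhere. Both remaining assertions follow.
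\end{proof}

Let $Z$ be the twist of $Y_K$ by $P$. It contains the twists $O^P_\ell$ and $O^P_2=P/\mu_\ell$, and so it carries the zero-cycle
\[
z=[O_\ell^P]-\tfrac{\ell-1}{2}\,[O_2^P]
\]
of degree one. The surface $Z$ is fibred over the twist $B$ of $\bP^1$. The conic $B$ has a zero-cycle of degree one, so $B\cong\bP^1_K$. Thus $Z$ is simply connected and $Z\to B$ is a semistable pencil.

\subsection*{Step 3. Rational points}
The $G$-invariant morphism $Y\to X$ induces a morphism $Z\to X_K$. By Theorem~\ref{horizontal}(2), the image in $X(K)$ of a rational point of $Z$ lies over some $s_0\in\bP^1(\bF_q)$. Its image in $B$ is then a rational point of the twist of the finite $\bF_q$-scheme $\psi^{-1}(s_0)$. This gives a point of $\bP^1(k)$ fixed by the image of $\rho$, which is all of $G(k)$. There is no such point, so $Z(K)=\emptyset$.

\subsection*{Step 4. The Brauer--Manin set}
We compare local points with a global finite subscheme. This is in the spirit of Harpaz--Skorobogatov \cite{HS}, who make the comparison along rational curves. We use Fact~\ref{ks} instead.

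\begin{claim}\label{local}
For every place $v$, there is a point $x_v\in Z(K_v)$ with $x_v\sim z$ on $Z_{K_v}$.
\end{claim}
\begin{proof}
Let $L/K_v$ be a finite extension, with residue field $\bF_L\subset L$, over which $P$ is unramified. Then $P_L$ descends to $\bF_L$. So the pair $(Z_L,O^P_L)$ is the base change of a form $(Y',O')$ of $(Y,O)$ over $\bF_L$. By Fact~\ref{ks}, each zero-cycle of degree zero on $Z_L$ that comes from $Y'$ is rationally trivial. Every cycle supported on $O^P_L$ comes from $Y'$.

Suppose first that $P$ is unramified at $v$, and take $L=K_v$. It suffices to find an $\bF_v$-point of $Y'$. If $\#\bF_v<8\ell$, then $O'$ has one, by Claim~\ref{torsor}. Otherwise, the base of the fibration on $Y'$ is a projective line with more than $8\ell$ rational points. The fibre over one of them is a smooth curve of genus one, and so has an $\bF_v$-point.

Suppose now that $P$ is ramified at $v$. Then inertia acts through a group of order two, and it fixes exactly one geometric point $x_v$ of $O^P$. Since inertia is normal in the decomposition group, $x_v$ is a $K_v$-point. Let $y$ be any other closed point of $O^P_{K_v}$, with residue field $L$. The group of order two acts freely on the geometric points of $y$, so $P_L$ is unramified. By the first paragraph, the tautological $L$-point over $y$ is rationally equivalent to $x_v$ on $Z_L$. Pushing forward, we get $y\sim[L:K_v]\cdot x_v$. Since $z$ is supported on $O^P$ and has degree one, $z\sim x_v$.
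\end{proof}

For any $\beta\in\Br(Z)$, Claim~\ref{local} and the reciprocity law for $\beta(z)\in\Br(K)$ give
\[
\sum_v\operatorname{inv}_v\beta(x_v)=\sum_v\operatorname{inv}_v\beta(z)=0.
\]
Hence $(x_v)\in Z(\bA_K)^{\Br}$, and Theorem~\ref{main}(1) follows. \qed

\part{Hypersurfaces over number fields}

\section{Hypersurfaces parametrised by abelian varieties}\label{families}

\begin{setting}\label{set}
Let $K\subset\bC$ be a number field satisfying (BL), let $n\geq3$ and $d\ge2n-1$. Let $\mathcal H\cong\bP^N$ be the projective space of forms of degree $d$ on $\bP^n$. Write $Z_F$ for the hypersurface defined by $F$.
\end{setting}

This section proves the following approximation result.

\begin{prop}\label{approx}
In Setting~\ref{set}, let $F_0\in\mathcal H(K)$ define a smooth hypersurface with a rational point, and let $S$ be a finite set of places. Then there are $F\in\mathcal H(K)$, arbitrarily close to $F_0$ at all places of $S$, such that $Z_F$ is smooth, $Z_F(\bA_K)\ne\emptyset$ and $Z_F(K)=\emptyset$.
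\end{prop}

\subsection{Preparation for the proof}

\begin{lem}\label{av}
For every $g\ge2$, there is a geometrically simple abelian variety $A$ of dimension $g$ over $K$ with the following property. For every finite set $S$ of places and every neighbourhood $\Omega$ of $0$ in $\prod_{v\in S}A(K_v)$, the set $A(K)\cap\Omega$ is Zariski dense.
\end{lem}
\begin{proof}
Let $f\in\bZ[x]$ be monic of degree $2g+1$, with the full symmetric group as Galois group. Let $p$ be an odd prime not dividing its discriminant, and put $c=p^{4g+2}f(p^{-2})\equiv1\bmod p$. The Jacobian $A$ of the curve $cy^2=f(x)$ has geometric endomorphism ring $\bZ$, by Zarhin's theorem \cite{Zar}.

The point $(p^{-2},p^{-2g-1})$ reduces modulo $p$ to the point at infinity. The difference of these two points is a non-zero element in the kernel of reduction, so it has infinite order. As $A$ is geometrically simple, $A(K)$ is Zariski dense. By compactness, finitely many translates of $A(K)\cap\Omega$ cover $A(K)$. So this set is dense as well.
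\end{proof}

\begin{lem}\label{nosection}
Let $A$ be a complex abelian variety of dimension at least $n$. Let $\mathcal Y\subset A\times\bP^n$ be a smooth, ample divisor of degree $d\geq 2$ on the fibres $\bP^n$. Then $\mathcal Y\to A$ has no rational section, even after base change to a connected finite \'etale cover of $A$.
\end{lem}
\begin{proof}
The assumptions are stable under such a base change, so it suffices to exclude a section over $A$. The closure of a section would have a class in $H^{2n-2}(\mathcal Y,\bZ)$ of degree one on a general fibre. We have $2n-2<\dim\mathcal Y$. By the Lefschetz hyperplane theorem, the class extends to $A\times\bP^n$. Its restriction to a fibre then comes from $H^{2n-2}(\bP^n,\bZ)$, so its degree is divisible by $d$.
\end{proof}

\subsection{Proof of Proposition~\ref{approx}}

\subsection*{Step 1. The family}
Let $A_1$ and $A_2$ be as in Lemma~\ref{av}, of dimensions $N$ and $n$, and put $A=A_1\times A_2$. Since $N>n$, the only non-zero abelian subvarieties of $A_\bC$ are the two factors and $A_\bC$ itself. Choose finite $K$-morphisms
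\[
(r_0:\dots:r_N):A_1\to\bP^N,\qquad (s_0:\dots:s_n):A_2\to\bP^n,
\]
the second of which sends $0$ to $(1:0:\dots:0)$. For general forms $F_{ij}$ of degree $d$ over $K$, let $\cX\subset A\times\bP^n$ be defined by
\[
r_0s_0F_0+\sum_{i=0}^N\sum_{j=1}^n r_is_jF_{ij}=0.
\]

\begin{claim}\label{slices}
There are dense open sets $A_i^\circ\subset A_i$ with the following properties.
\begin{enumerate}
\item For $a_1\in A_1^\circ$, the restriction of $\cX$ to $\{a_1\}\times A_2$ is a smooth, ample divisor in $A_2\times\bP^n$. Its fibre over $0$ is $Z_{F_0}$. It is pulled back from a linear subspace of $\mathcal H$ that contains only geometrically integral hypersurfaces.
\item For $a_2\in A_2^\circ$, the restriction of $\cX$ to $A_1\times\{a_2\}$ is a smooth, ample divisor in $A_1\times\bP^n$. It is given by a surjective morphism $A_1\to\mathcal H$.
\end{enumerate}
\end{claim}
\begin{proof}
We restrict to $r_0\neq0$. The conditions verified below are open, so it is enough to check them for one $a_1$ and one $a_2$, with $F_{ij}$ general. Ampleness holds because the two morphisms are finite.

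Fix $a_1$. The restriction is $s_0F_0+\sum_js_jG_j=0$, with general forms $G_1,\dots,G_n$. By Bertini's theorem it is smooth away from $s_1=\dots=s_n=0$. Over that locus the fibres equal $Z_{F_0}$, so it is smooth there as well.

Let $\mathcal R\subset\mathcal H$ be the closed set of forms that factor over an algebraic closure. By convexity of $e\mapsto\binom{n+e}{n}$, its largest component consists of the forms with a linear factor. So its codimension is
\[
\tbinom{n+d-1}{n-1}-n\ \ge\ n^2-n\ >\ n.
\]
As $F_0\notin\mathcal R$, the general $n$-plane $\langle F_0,G_1,\dots,G_n\rangle$ through $F_0$ misses $\mathcal R$.

Next fix $a_2$ with $s_1(a_2)\neq0$. The restriction is $\sum_ir_iH_i=0$, where $H_0,\dots,H_N$ is a general basis of the space of forms. Bertini's theorem gives Item~(2).
\end{proof}

By Fact~\ref{evx} and Claim~\ref{slices}(2), there is a countable union $W$ of proper closed subsets of $A_\bC$ with the following property. Each $a\notin W$ lies in $A_1^\circ\times A_2^\circ$, and all positive-dimensional subvarieties of the fibre $\cX_a$ are of general type.

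\subsection*{Step 2. Subvarieties that dominate $A$}

\begin{claim}\label{ineq}
Let $T$ be a smooth, projective complex variety, and let $T\to\cX_\bC$ be generically finite onto its image. Assume that the image of $T$ in $A_\bC$ is a translate $a+B$ of an abelian subvariety, not contained in $W$. Then $\kappa(T)\ge\dim T-\dim B$.
\end{claim}
\begin{proof}
Let $T\to T'\to a+B$ be the Stein factorisation. Since $T'$ is finite over an abelian variety, $\kappa(T')\ge0$. A very general fibre of $T\to T'$ maps generically finitely onto a subvariety of some $\cX_b$ with $b\notin W$. It is therefore of general type or a point. Now apply Fact~\ref{kod}(1).
\end{proof}

\begin{claim}\label{gt}
Every subvariety of $\cX_\bC$ that dominates $A_\bC$ is of general type.
\end{claim}
\begin{proof}
Let $Y$ be a resolution of such a subvariety. Claim~\ref{ineq} gives $\kappa(Y)\ge0$. Assume that $Y$ is not of general type. Blowing up further, we may suppose that its Iitaka fibration is a morphism. A very general fibre $T$ is smooth, with $\dim T>0$ and $\kappa(T)=0$. It maps birationally onto its image in $\cX_\bC$, and its image in $A_\bC$ is not contained in $W$.

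By Fact~\ref{kod}(2), the latter image is a translate $a+B$ of an abelian subvariety. Claim~\ref{ineq} forces $\dim B=\dim T$. It follows that $T\to\Alb(T)$ is birational and that $\Alb(T)\to a+B$ is finite \'etale. So $\cX$ acquires a rational section over $\Alb(T)$.

Choose a point of $\Alb(T)$ at which this section is defined and whose image $b$ is not in $W$. Since $B\neq0$, it contains one of the two factors $A_i$. Restrict the section to the component of the preimage of $b+A_i$ that passes through the chosen point. By Claim~\ref{slices}, the result contradicts Lemma~\ref{nosection}.
\end{proof}

Each irreducible component of the Zariski closure of $\cX(K)$ has dense rational points, so it is geometrically integral. By (BL) and Claim~\ref{gt}, none of these components dominates $A$. The image of $\cX(K)$ is thus contained in a proper closed subset $\Sigma\subset A$. This is the only use of (BL) in the proof of Theorem~\ref{hyp}.

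\subsection*{Step 3. Local points, end of proof}
Choose $a_1\in A_1^\circ(K)$ with $\{a_1\}\times A_2\not\subset\Sigma$. Let $\Lambda\subset\mathcal H$ be the linear subspace of Claim~\ref{slices}(1). The set $\mathcal R$ is the generic fibre of the closed locus of factorisable forms over $\bZ$, and $\Lambda\cap\mathcal R=\emptyset$. Hence, for almost all $v$, every member of $\Lambda(K_v)$ has geometrically integral reduction. Enlarging $S$, we may assume by Fact~\ref{lw} that every member of $\Lambda(K)$ has $K_v$-points for all $v\notin S$. We may also assume that $S\neq\emptyset$.

By Lemma~\ref{av}, there are points $a_2\in A_2(K)$ with $(a_1,a_2)\notin\Sigma$ that are arbitrarily close to $0$ at all places of $S$. The fibre $Z_F$ of $\cX$ over $(a_1,a_2)$ has no rational point, and $F\in\Lambda(K)$ is as close to $F_0$ as we like. If it is close enough, then $Z_F$ is smooth, and it has $K_v$-points for $v\in S$ by the implicit function theorem. \qed

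\section{The Brauer group --- proof of Theorem~\ref{hyp}}\label{brauer}

We keep Setting~\ref{set} and write $\Gamma$ for the absolute Galois group of $K$.

\subsection*{Step 1. A criterion}
Let $Z\subset\bP^n_K$ be a smooth hypersurface. By the Lefschetz theorems, $Z$ is simply connected, its integral cohomology is torsion-free, and the hyperplane class $h$ is primitive. Put $M_e=H^2(Z_{\overline K},\mu_e)/\langle h\rangle$.

\begin{claim}\label{crit}
If $M_\ell^\Gamma=0$ for all primes $\ell$, then $\Br(K)\to\Br(Z)$ is surjective.
\end{claim}
\begin{proof}
By d\'evissage, $M_e^\Gamma=0$ for all $e$. Since $H^1(Z_{\overline K},\mu_e)=0$, the sequence
\[
H^2(K,\mu_e)\to H^2(Z,\mu_e)\to H^2(Z_{\overline K},\mu_e)^\Gamma=\langle h\rangle
\]
is exact. The middle group surjects onto $\Br(Z)[e]$, and this surjection kills the class of $\cO_Z(1)$.
\end{proof}

The map $\Br(K)\to\Br(Z)$ is injective whenever $Z(\bA_K)\neq\emptyset$. Let $\mathcal U\to\mathcal H^\circ$ be the universal smooth hypersurface. The variety $\mathcal U$ is smooth and $K$-rational, so it satisfies weak approximation. This gives a form $F_0$ in all the $U_v$ for which $Z_{F_0}$ is smooth and has a rational point. If $n\ge4$, then $M_\ell=0$ for all $\ell$, and Proposition~\ref{approx} finishes the proof.

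From now on let $n=3$. We show that the assumption of Claim~\ref{crit} can be enforced by open conditions at finitely many places.

\subsection*{Step 2. Primes not dividing $d$}
Choose two places $w\notin S$ with distinct residue characteristics, prime to $d$. Take them so large that the Fermat curve of degree $d$ has an $\bF_w$-point. Let $\varpi$ be a uniformiser at $w$, and let $U_w$ be the open set of surfaces that have an integral equation
\[
F\equiv x_0^d+x_1^d+x_2^d+\varpi x_3^d \pmod{\varpi^2}.
\]
These surfaces have $K_w$-points by Hensel's lemma. Over $K_w(\varpi^{1/d})$, the substitution $y=\varpi^{1/d}x_3$ gives a smooth model, whose special fibre is the Fermat surface $x_0^d+x_1^d+x_2^d+y^d=0$.

Let $\ell$ be prime to $d$ and to $w$. Smooth and proper base change identifies $H^2(Z_{\overline K},\mu_\ell)$ with the cohomology of the Fermat surface. Under this identification, inertia acts through the full group $\mu_d$ of scalings of $y$. The quotient by this group is $\bP^2$. Since $\ell\nmid d$, taking $\mu_d$-invariants is exact, and the invariant classes are those pulled back from $\bP^2$. So $M_\ell$ has no non-zero inertia invariants.

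Thus $M^\Gamma_\ell=0$ for all $\ell\nmid d$ whenever $F$ lies in both sets $U_w$. We add the two places to $S$.

\subsection*{Step 3. Primes dividing $d$}
Here we specialise the monodromy group by Hilbert irreducibility, as Terasoma \cite{Ter} does for Picard numbers. The groups $M_\ell$ form a local system on $\mathcal H^\circ$.

\begin{claim}\label{mono}
The geometric monodromy group has no non-zero invariants in $M_\ell$.
\end{claim}
\begin{proof}
Work over $\bC$, and let $L=h^\perp\subset H^2(Z,\bZ)$. By unimodularity, $M_\ell\cong\operatorname{Hom}(L,\bZ/\ell)$. The lattice $L$ is generated by vanishing cycles. For each vanishing cycle $\delta$ there is another one, $\delta'$, with $\delta\cdot\delta'=1$; see \cite{Bea}. If $x\in M_\ell$ is invariant, the Picard--Lefschetz formula gives $(x\cdot\delta)\,\delta=0$ in $M_\ell$. Pairing with $\delta'$ shows that $x\cdot\delta=0$. This holds for all $\delta$, so $x=0$.
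\end{proof}

Let $\Pi$ be the finite group through which the arithmetic fundamental group of $\mathcal H^\circ$ acts on $\bigoplus_{\ell\mid d}M_\ell$. The associated connected $\Pi$-cover of $\mathcal H^\circ$ stays connected over $\mathcal U$, because $\mathcal U\to\mathcal H^\circ$ has geometrically connected fibres. Hilbert irreducibility with weak approximation \cite{Eke}, applied to $\mathcal U$, now gives a form $F_0$ with three properties: it lies in $U_v$ for all $v\in S$, the smooth surface $Z_{F_0}$ has a rational point, and the associated homomorphism $\Gamma\to\Pi$ is surjective.

By Chebotarev's theorem, there are finitely many places whose Frobenius elements represent all conjugacy classes of $\Pi$. Suppose that $F\in\mathcal H^\circ(K)$ is close to $F_0$ at these places. By Krasner's lemma, the fibres of the cover over $F$ and $F_0$ are isomorphic as $\Pi$-torsors over each of the corresponding completions. So the image of $\Gamma$ for $F$ meets every conjugacy class of $\Pi$, and therefore equals $\Pi$. Claim~\ref{mono} then gives $M_\ell^\Gamma=0$ for all $\ell\mid d$.

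\subsection*{Step 4. End of proof}
Apply Proposition~\ref{approx} to $F_0$, using the places of $S$ and those of Step~3. The resulting surface lies in every $U_v$, has points everywhere locally, and has no rational point. It satisfies the assumption of Claim~\ref{crit} by Steps~2 and~3. This proves Theorem~\ref{hyp}, and with it Theorem~\ref{main}(2). \qed

\section{Sections of the Fermat hypersurface --- proof of Theorem~\ref{real}}

As in \cite{SW, Po01}, we cut down a fixed variety with few rational points. As in \cite{CTPS}, we use a real place to keep away from those points.

Let $\Phi\subset\bP^{n+1}_K$ be the hypersurface $x_0^d+\dots+x_n^d=y^d$, and let $Z_c$ be its section by the hyperplane $y=c\cdot x$. Since $d\ge n+3$, the variety $\Phi$ is of general type. By (BL), the Zariski closure $\Sigma$ of $\Phi(K)$ is a proper subset.

\subsection*{Step 1. The real place}
Fix a real place $v_0$. As $d$ is even, $\Phi(\bR)$ lies in the chart $y=1$, where it is the boundary of a compact, strictly convex body. It is Zariski dense in $\Phi$, so we can choose $\xi\in\Phi(\bR)\setminus\Sigma(\bR)$. The tangent hyperplane $c^*\cdot x=1$ at $\xi$ meets $\Phi(\bR)$ only in $\xi$. It therefore misses the compact set $\Sigma(\bR)$, and so does the hyperplane $c\cdot x=1$ for all $c$ near $c^*$.

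Let $U_{v_0}$ be the set of those $c$ near $c^*$ for which $c\cdot\xi>1$ and $Z_c$ is smooth. It is open and non-empty. For $c\in U_{v_0}$ we have $Z_c(\bR)\neq\emptyset$, because $\Phi(\bR)$ is connected and contains both $\xi$ and $-\xi$. If moreover $c\in K^{n+1}$, then $Z_c(K)\subset Z_c(\bR)\cap\Sigma(\bR)=\emptyset$.

\subsection*{Step 2. The other places}
In characteristic prime to $d$, every hyperplane section of the smooth hypersurface $\Phi$ has only isolated singularities, so it is geometrically integral. By Fact~\ref{lw}, there is a finite set $S\ni v_0$, independent of $c$, such that $Z_c(K_v)\ne\emptyset$ for all $v\notin S$.

For $c=(1,1,0,\dots,0)$, the point $(1:0:\dots:0)$ is a smooth point of $Z_c$. For each $v\in S\setminus\{v_0\}$, there is thus a neighbourhood $U_v$ of this vector on which $Z_c(K_v)\neq\emptyset$.

Put $U=\prod_{v\in S}U_v$. For $c\in K^{n+1}\cap U$, the hypersurface $Z_c$ is smooth, has points everywhere locally, and has no rational point. Since $n\ge4$, Claim~\ref{crit} shows that $Z_c(\bA_K)^{\Br}=Z_c(\bA_K)$; the proof of that claim puts no restriction on the degree. \qed

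\begin{thebibliography}{CTPS}

\bibitem[AM]{AM} M.~Artin and J.~S.~Milne, \emph{Duality in the flat cohomology of curves}, Invent. Math. 35 (1976).

\bibitem[Bea]{Bea} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[CHM]{CHM} L.~Caporaso, J.~Harris and B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997).

\bibitem[CTPS]{CTPS} J.-L.~Colliot-Th\'el\`ene, A.~P\'al and A.~N.~Skorobogatov, \emph{Pathologies of the Brauer--Manin obstruction}, Math. Z. 282 (2016).

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[Ein]{Ein} L.~Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. 94 (1988); part II, Math. Ann. 289 (1991).

\bibitem[Eke]{Eke} T.~Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, Progr. Math. 91, Birkh\"auser, 1990.

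\bibitem[HS]{HS} Y.~Harpaz and A.~N.~Skorobogatov, \emph{Singular curves and the \'etale Brauer--Manin obstruction for surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[Kaw]{Kaw} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[KPS]{KPS} S.~Kebekus, J.~V.~Pereira and A.~Smeets, \emph{Failure of the Brauer--Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell}, arXiv:1905.02795.

\bibitem[KS]{KS} K.~Kato and S.~Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. 118 (1983).

\bibitem[Po01]{Po01} B.~Poonen, \emph{The Hasse principle for complete intersections in projective space}, Progr. Math. 199, Birkh\"auser, 2001.

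\bibitem[Po10]{Po10} B.~Poonen, \emph{Insufficiency of the Brauer--Manin obstruction applied to \'etale covers}, Ann. of Math. 171 (2010).

\bibitem[RD]{RD} \emph{On rational distance sets in Euclidean space (Erd\H{o}s Problem 212)}, preprint, arXiv:2612.20755.

\bibitem[Sko]{Sko} A.~N.~Skorobogatov, \emph{Beyond the Manin obstruction}, Invent. Math. 135 (1999).

\bibitem[Sme]{Sme} A.~Smeets, \emph{Insufficiency of the \'etale Brauer--Manin obstruction: towards a simply connected example}, Amer. J. Math. 139 (2017).

\bibitem[SW]{SW} P.~Sarnak and L.~Wang, \emph{Some hypersurfaces in $\bP^4$ and the Hasse-principle}, C. R. Acad. Sci. Paris 321 (1995).

\bibitem[Ter]{Ter} T.~Terasoma, \emph{Complete intersections with middle Picard number 1 defined over $\bQ$}, Math. Z. 189 (1985).

\bibitem[Ulm]{Ulm} D.~Ulmer, \emph{$p$-descent in characteristic $p$}, Duke Math. J. 62 (1991).

\bibitem[Val]{Val} D.~Valloni, \emph{The Brauer--Manin obstruction to weak approximation on a constant K3 surface}, arXiv:2611.33908.

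\bibitem[Voi]{Voi} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996); correction, ibid. 49 (1998).

\bibitem[Vol]{Vol} J.~F.~Voloch, \emph{Explicit $p$-descent for elliptic curves in characteristic $p$}, Compositio Math. 74 (1990).

\bibitem[Xu]{Xu} G.~Xu, \emph{Subvarieties of general hypersurfaces in projective space}, J. Differential Geom. 39 (1994).

\bibitem[Zar]{Zar} Yu.~G.~Zarhin, \emph{Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. 7 (2000).

\end{thebibliography}
\end{document}
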